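\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad \textrm{and} \quad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Random Walks with Asymptotically Prescribed Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the speed of simple random walk on a finitely generated group can be prescribed up to a factor $1+o(1)$. If $f$ is non-decreasing, $f(x)/x$ decreases to zero and $f(x)/\sqrt{x\log x}$ tends to infinity, then there is a Cayley graph on which $|X_n|/f(n)$ converges to $1$ in $L^1$. For these functions, this solves the asymptotically exact form of Vershik's inverse problem; the solutions of Amir-Vir\'ag and Brieussel-Zheng determine the speed up to multiplicative constants. In particular, every exponent between $1/2$ and $1$ occurs in a law of large numbers for the word length.
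\end{abstract}

\maketitle

\section{Cayley graphs and their speed functions}

Let $G$ be an infinite group with a finite symmetric generating set $S$, and let $|g|$ denote the word length of $g\in G$. The \emph{simple random walk} $X_n$ is the product of $n$ independent uniform elements of $S$, and its \emph{speed function} is
\[
L(n)=\bE|X_n|, \quad \textrm{for $n\geq 1$}.
\]
A function $f:[1,\infty)\to(0,\infty)$ is \emph{quasi-concave} if both $f(x)$ and $x/f(x)$ are non-decreasing. Such a function is continuous. Since $L$ is sub-additive, and since $L(2m)\leq 2L(n)$ for $m\leq n$ by symmetry, every speed function is comparable to a quasi-concave function. By a theorem of Lee-Peres \cite{LP}, it is bounded below by a positive multiple of $\sqrt n$.

A question attributed to Vershik (see \cite{AV}) asks which speed functions occur. The closest earlier result is the following.

\begin{theorem}[Brieussel-Zheng \cite{BZ1}]
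\label{BZ}
There is a constant $C$ with the following property. If $f$ is quasi-concave, $f(1)=1$ and $f(x)/\sqrt x$ is non-decreasing, then some symmetric finitely supported random walk on a finitely generated group has speed between $f/C$ and $Cf$.
\end{theorem}

Above $\sqrt{x\log x}$, we shall remove the constant $C$, and we shall prescribe the distance itself along with its mean.

\begin{theorem}
\label{main}
Let $f$ be a quasi-concave function such that
\[
\lim_{x\to\infty}\frac{f(x)}{x}=0 \qand \lim_{x\to\infty}\frac{f(x)}{\sqrt{x\log x}}=\infty.
\]
Then there is a (locally finite)-by-$\bZ$ group, with a symmetric generating set of $128$ elements, whose simple random walk satisfies
\[
\lim_n \bE\,\Big|\frac{|X_n|}{f(n)}-1\Big|=0.
\]
In particular, $L(n)\sim f(n)$.
\end{theorem}

\begin{remark}
Speeds strictly between $\sqrt n$ and $n$ were first found by Erschler, see \cite{E1}. Amir-Vir\'ag \cite{AV} realized regular functions between $n^{3/4}$ and $n^{1-\eps}$ up to constants. A law of large numbers with a sublinear normalization was proved by Erschler-Zheng \cite{EZ} for lamplighter groups over $\bZ^2$, where the speed has order $n/\log n$. Theorem \ref{main} says nothing about functions between $\sqrt x$ and $\sqrt{x\log x}$, and we do not claim that every speed function is asymptotic to a quasi-concave one.
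\end{remark}

The entropy of $X_n$ is always a concave function of $n$. The second part of the next corollary shows that the speed need not be concave even asymptotically.

\begin{corollary}
For every $1/2<\beta<1$ and $c>0$ there is a Cayley graph on which $|X_n|/n^\beta\to c$ in $L^1$. There is also a Cayley graph whose speed function is not asymptotic to any concave function.
\end{corollary}

\begin{proof}
The first assertion is the case $f(x)=cx^\beta$. For the second, let $f$ be continuous, constant on each $[8^k,2\cdot 8^k]$ and proportional to $x$ on each $[2\cdot 8^k,8^{k+1}]$. Then $f$ is comparable to $x^{2/3}$, and $f(x/2)+f(3x/2)=\frac52 f(x)$ for $x=2\cdot 8^k$.
\end{proof}

\begin{remark}
Our groups are diagonal products of wreath products in which the generators of the lamp group are placed far apart. This scheme is due to Brieussel \cite{B} and Brieussel-Zheng \cite{BZ1}, and its version with finite cyclic bases appears in \cite{BZ2}. Large cyclic lamps, whose cost dominates the cost of reaching them, are used in the spirit of \cite{AV}, and Lemma \ref{moves} is a variant of the commutator trick of Neumann-Neumann \cite{NN}.

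Two further features give the exact asymptotics. Each factor has a speed close to $\min(an,D)$, with a sharp corner. Moreover, a single word $t^\ell t^{-\ell}$, with insertions of negligible total length, writes in all the factors at once. The word length is then asymptotic to the \emph{maximum} of the contributions of the factors, and every quasi-concave function is a supremum of functions $\min(ax,D)$.
\end{remark}

\section{Circuits}

\subsection{The lamp groups}
Let $d\geq 6$ be even, and let $P<\GL_d(\bZ)$ be generated by the even permutations of the coordinates and the changes of an even number of signs. Note that $-1\in P$. The $P$-orbit of $\mathbf 1=(1,\ldots,1)$ consists of the \emph{even sign vectors}, that is, the elements of $\{\pm1\}^d$ with an even number of minus signs. They generate a lattice $\cL$ which contains $4\bZ^d$.

Put $\Gamma=\SL_3(\bZ)\times P$. Identifying permutations with their matrices, we define two involutions in $\Gamma$ by
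\[
\sigma_0=\big(-(12),(12)(45)\big) \qand \sigma_1=\big(-(23),(23)(45)\big).
\]
Both components of $[\sigma_0,\sigma_1]$ are $3$-cycles. A $3$-cycle normally generates $P$. It also normally generates $\SL_3(\bZ)$: in the quotient, the elementary matrices $e_{12}$ and $e_{23}$ agree, so $e_{13}=[e_{12},e_{23}]$ and all its conjugates vanish. Both factors of $\Gamma$ are perfect, and therefore
\begin{equation}
\label{normgen}
[\sigma_0,\sigma_1] \textrm{ normally generates } \Gamma.
\end{equation}
In particular, both factors are generated by involutions. We continue the list with involutions $\sigma_2,\ldots,\sigma_R$, taking first a set which generates $\SL_3(\bZ)\times\{1\}$ and then a set which generates $\{1\}\times P$. The list depends only on $d$.

Given a prime $p$ and an even integer $\rho\geq 2$, we set
\[
H=\SL_3(\bF_p), \quad Q=H\times P, \quad V=(\cL/2\rho\bZ^d)^H \qand \Lambda=V\rtimes Q,
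\]
where $H$ acts on $V$ by left translations and $P$ acts on the values. We regard the $\sigma_l$ as generators of the quotient $Q$ of $\Gamma$. Let $v\in V$ take the value $\mathbf 1$ at the identity of $H$ and vanish elsewhere. The vectors $qv$, for $q\in Q$, are called \emph{atoms}; the negative of an atom is an atom. The function
\[
\|w\|=\sum_{y\in H}\,\max_{1\leq \iota\leq d}\dist\big(w(y)_\iota,2\rho\bZ\big), \quad \textrm{for $w\in V$},
\]
is sub-additive and $Q$-invariant, and it equals $1$ on atoms.

\subsection{The diagonal product}
Let $E=(\bZ/2)^3$, with basis $c_0,c_1,c_2$, and let
\[
F=E*\langle t\rangle \qand S=EtE\cup Et^{-1}E.
\]
We denote by $\pi:F\to\bZ$ the exponent sum of $t$. There is a natural map from $F$ onto the lamplighter group $E\wr\bZ$, and it is injective on the $128$ elements of $S$.

A \emph{circuit} consists of $d,p,\rho$ as above, together with a power $M$ of $4$, a power $b$ of $2$, a positive odd multiple $\kappa$ of $b$ and an integer $j$, such that
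\[
2\leq j\leq b \qand R\kappa\leq M/100.
\]
The points $u_l=M/2+l\kappa$ of $\bZ/M$, for $0\leq l\leq R$, are its \emph{control sites}, and $\pm j$ are its \emph{sign sites}. A circuit determines maps $\lambda_z:F\to\Lambda$, for $z\in\bZ/M$, by the cocycle rule
\[
\lambda_z(gh)=\lambda_z(g)\,\lambda_{z+\pi(g)}(h)
\]
and the values
\[
\lambda_{-1}(t)=(v,1), \quad \lambda_{u_l}(c_{\min(l,2)})=(0,\sigma_l) \qand \lambda_{\pm j}(c_2)=(0,-1),
\]
all other values on $t,c_0,c_1,c_2$ being trivial. Each site responds to only one of the $c_l$, so this is well-defined and gives a homomorphism $F\to\Lambda\wr\bZ/M$. We write
\[
\lambda_z(g)=(w_z(g),q_z(g)).
\]

It helps to think of a particle which starts at $z$ and is moved by the letters $t^{\pm1}$. The letters from $E$ are \emph{switches}, which change the current state $q\in Q$ when the particle is at a site. Each time the particle crosses the edge $\{-1,0\}$, the atom $\pm qv$ is added to $w$, with a sign given by the direction.

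A sequence of circuits, indexed by $i\geq 1$, is \emph{admissible} if $j_i\to\infty$ and, for $i\neq i'$,
\[
M_i<M_{i'}\implies b_i<b_{i'}, \qquad M_i=M_{i'}\implies b_i=b_{i'} \textrm{ and } \kappa_i\neq\kappa_{i'}.
\]
We associate to it the image $G$ of $F$ in
\[
(E\wr\bZ)\times\prod_i\big(\Lambda_i\wr\bZ/M_i\big),
\]
with the generating set $S$. We drop the index $i$ when only one circuit is in play.

For each circuit, $\sum_z\|w_z(g)\|$ is a sub-additive function of $g$ which equals $1$ on $S$. Hence
\begin{equation}
\label{lower}
|g|\geq\sum_{z\in\bZ/M}\|w_z(g)\|, \quad \textrm{for all $g\in G$}.
\end{equation}

\section{Writing in all circuits at once}

A \emph{path} of length $T$ in $Q$ is a sequence $1=p_0,p_1,\ldots,p_T$ in which each $p_{k-1}^{-1}p_k$ is trivial or equals some $\sigma_l$. We say that $g$ has \emph{type $(m,T)$} in a circuit if, for every $z$, there is such a path with $p_T=\pm q_z(g)$ for which $w_z(g)$ is a sum of at most $m$ atoms of the form $\pm p_kv$. The next estimate complements \eqref{lower}. What matters is that its first term is a maximum, with coefficient one.

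\begin{proposition}
\label{length}
Suppose that $g\in G$ is trivial in $E\wr\bZ$ and in all circuits outside a finite set $I$, and that it has type $(m_i,T_i)$ in each circuit $i\in I$. Then, for all integers $W_i\geq 1$,
\[
|g|\leq\max_{i\in I}M_im_i+\sum_{i\in I}C_iM_i\Big(\frac{m_i}{W_i}+W_i(T_i+1)\Big),
\]
where $C_i$ depends only on $d_i$ and $M_i/b_i$.
\end{proposition}

A \emph{move} in a circuit is an element of $G$ which is trivial in $E\wr\bZ$ and in all other circuits, and for which every $\lambda_z$ is trivial or equals some $(0,\sigma_l)$.

\begin{lemma}
\label{moves}
Every function $\bZ/M\to\{1,\sigma_0,\ldots,\sigma_R\}$ is realized by a move of length at most $CM$, where $C$ depends only on $d$ and $M/b$.
\end{lemma}

To apply the proposition, we need estimates of types. A word in $S$ has a trajectory in $\bZ$. We let $N_\beta$ be the largest number of non-overlapping time intervals over each of which the trajectory is displaced by at least $\beta$. Now cut the word at the times when the particle started at $z$ visits a control site. On each piece the state is constant up to sign, so the piece contributes an integer multiple of one atom, the integer being a signed count of crossings. The sum of the absolute values of these integers is the \emph{mass} $m_z$ of the word. It bounds $\|w_z\|$ and is sub-additive under concatenation.

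\begin{lemma}
\label{types}
The following hold in every circuit.
\begin{enumerate}[(i)]
\item Every element has type $(m,3|Q|)$ with $m=|H|\big((1+3/d)\rho+C\big)$, where $C$ depends only on $d$.
\item A word has type $(\max_z m_z,N_b+1)$, and $m_z\leq N_j+2$ for all $z$.
\item A word with $N_j=0$ which is trivial in $E\wr\bZ$ is trivial in the circuit.
\end{enumerate}
\end{lemma}

By (iii), the kernel of $G\to E\wr\bZ$ lies in a direct sum of finite groups, so $G$ is (locally finite)-by-$\bZ$.

\begin{proof}[Proof of Lemma \ref{moves}]
Let $Y\subset[0,M)$ be contained in a block of $b$ consecutive integers. It suffices to realize, for each $l$, the function which equals $\sigma_l$ on $Y$ and is trivial elsewhere, since any function is a product of $(R+1)M/b$ of these. Put
\[
g_l=\prod_{y\in Y}t^{u_l-y}\,c_{\min(l,2)}\,t^{y-u_l},
\]
with the factors in increasing order of $y$, so that $|g_l|=O(M)$. Distinct sites are at least $b$ apart, and the particle does not cross $\{-1,0\}$ when it goes from $z\in Y$ to $z+u_l-y\in[0,M)$. Therefore
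\begin{equation}
\label{gl}
\lambda_z(g_l)=(0,\sigma_l), \quad \textrm{for $z\in Y$}.
\end{equation}
Define
\[
h_0=g_0\,t^{M/4}g_0^{-1}t^{-M/4}, \quad h_1=g_1\,t^{-M/4}g_1^{-1}t^{M/4} \qand h=[h_0,h_1].
\]
Then $h$ is trivial in $E\wr\bZ$. Consider any circuit of the sequence, and mark its data by primes.

If $M'<M$, then $M'$ divides $M/4$. The values of $\lambda'_z$ on powers of $t$ lie in the abelian normal subgroup $V'$, and hence so do $\lambda'_z(h_0)$ and $\lambda'_z(h_1)$. Thus $h$ is trivial in this circuit.

Suppose that $M'\geq M$. For $l=0,1$, only the site $u'_l$ responds to $c_l$, so $\lambda'_z(g_l)$ is trivial unless $z\in Y+u'_l-u_l$ modulo $M'$. If $\lambda'_z(h_0)$ and $\lambda'_z(h_1)$ are both non-trivial, it follows that
\[
\kappa'-\kappa\equiv y_0-y_1 \pmod{M/4}, \quad \textrm{for some $y_0,y_1\in Y$}.
\]
As $b$ divides $\kappa$, $\kappa'$ and $M/4$, we get $y_0=y_1$ and $\kappa'\equiv\kappa$ modulo $M/4$. If $M'>M$, this is impossible, because $\kappa'$ and $M/4$ are even multiples of $b$ while $\kappa$ is an odd one. If $M'=M$, it gives $\kappa'=\kappa$. So $h$ is trivial in all circuits except the given one.

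In the given circuit, $h_0$ is supported on $Y\cup(Y-M/4)$ and $h_1$ on $Y\cup(Y+M/4)$. By \eqref{gl}, the value $\lambda_z(h)$ is $(0,[\sigma_0,\sigma_1])$ on $Y$ and is trivial elsewhere. By \eqref{normgen}, each $\sigma_l$ is a product of conjugates of $[\sigma_0,\sigma_1]^{\pm1}$ by words in $\sigma_0,\ldots,\sigma_R$, and this expression depends only on $d$. The same expression in $h$ and $g_0,\ldots,g_R$ is the required move.
\end{proof}

\begin{proof}[Proof of Proposition \ref{length}]
Fix a circuit in $I$. The element $-1$ has length at most $C(d)$ in the $\sigma_l$. Hence, for each $z$, there is a closed path $1=p_0,\ldots,p_{T'}=1$ which passes through $q_z(g)$, whose set of points is invariant under $-1$, and for which
\[
w_z(g)=\sum_{k=1}^{T'}n_k\,p_kv, \quad \textrm{with $n_k\geq 0$ and $\sum_k n_k\leq m$}.
\]
We may take the same length $T'\leq C(d)(T+1)$ for all $z$. The sum $\sum_k n_k$ is even. Indeed, the homomorphism $w\mapsto\sum_y w(y)_1 \bmod 2$ is $1$ on atoms, and a closed trajectory in $\bZ$ crosses every edge an even number of times.

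We first describe a basic word. Let $W\geq 1$, and suppose that for each $z$ we are given integers $n_k^{\pm}\geq 0$ with $\sum_k n_k^+=\sum_k n_k^-\leq K$. After adding the same amount to $n_{T'}^+$ and $n_{T'}^-$, we may assume that both sums equal $K$. Write down $K+T'$ blocks $t^{WM}$, followed by $K+T'$ blocks $t^{-WM}$, and insert one move in front of each block. By Lemma \ref{moves}, we can choose the moves so that, for every $z$, the state follows the closed path twice. It is to equal $p_k$ during $1+n_k^+$ of the forward blocks and during $1+n_k^-$ of the backward blocks. Since $\lambda_z(t^M)=(v,1)$, the resulting word has
\begin{equation}
\label{basic}
\lambda_z=\Big(W\sum_k(n_k^+-n_k^-)\,p_kv,\,1\Big),
\end{equation}
and it is trivial in $E\wr\bZ$ and in all other circuits.

Write $n_k=2Wn_k^++n_k'$ with $0\leq n_k'<2W$. Obtain $n^-$ from $n^+$ by transferring each $n_k^+$ to an index $k'$ with $p_{k'}=-p_k$. We may take $K=\lfloor m/2W\rfloor$, and \eqref{basic} then produces $w_z(g)-\sum_k n_k'p_kv$.

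These words can be superposed. Let
\[
\ell=\max_{i\in I}W_iM_i(K_i+T_i'), \quad \textrm{so that} \quad 2\ell\leq\max_{i\in I}M_im_i+2\sum_{i\in I}W_iM_iT_i'.
\]
For each $i\in I$, insert the forward moves of circuit $i$ in the initial segment of $t^\ell t^{-\ell}$ of length $W_iM_i(K_i+T_i')$, and its backward moves in the terminal segment of the same length. In circuit $i$, the moves of the other circuits are trivial and the middle part of the word cancels, so \eqref{basic} still holds. The moves of circuit $i$ have total length at most $2C M_i(K_i+T_i')$.

The rest is done in one circuit at a time. The remainder $\sum_k n_k'p_kv$ is a sum of an even number of atoms, fewer than $2WT'$. We produce it by a basic word with blocks $t^{\pm M}$, writing half of the atoms in the forward blocks and the other half, from the opposite states, in the backward blocks. Finally, $T'$ moves produce $(0,q_z(g))$. These two steps have total length $O(MWT')$, with a constant depending only on $d$ and $M/b$.
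\end{proof}

\begin{proof}[Proof of Lemma \ref{types}]
(i) There is a path of length $3|Q|$ which visits all of $Q$ and ends at any given point. It remains to write each element of $\cL/2\rho\bZ^d$ as a short sum of even sign vectors. Choose a representative in $[-\rho,\rho]^d$. If $u$ is an odd sign vector, then its $d$ neighbours in $\{\pm1\}^d$ are even and add up to $(d-2)u$. So the representative is a non-negative real combination of even sign vectors, with total weight at most $\rho d/(d-2)\leq(1+3/d)\rho$. After rounding the weights down, we are left with an element of the finite set $\cL\cap[-2^d,2^d]^d$, and this is a sum of at most $C(d)$ even sign vectors.

(ii) Let a \emph{run} begin at a visit to a control site and end when the particle is next at distance $b$ from that site. There are at most $N_b+1$ runs. During a run no atom is added, and the state is multiplied by $1$ or by a single $\sigma_l$. Outside the runs, only the sign of the state changes. This gives the type. Next, cut the word at all visits to sites of either kind. On each piece the state is constant and the net number of crossings is $0$ or $\pm1$. Except on the first and last pieces, it is non-zero only if the particle goes from one sign site to the other. Thus $m_z\leq N_j+2$.

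(iii) The trajectory has diameter less than $j$. Either the particle meets no site, and then its crossings cancel, or it meets a single site and never crosses $\{-1,0\}$, and then the switches at that site cancel.
\end{proof}

\section{The walk on one circuit}

We now read $X_n$ as a word. Its trajectory is a simple random walk on $\bZ$, and its switches are independent and uniform in $E$. We write $m_z(n)$ for its mass, and attach to a circuit the numbers
\[
J=\sqrt{\frac{M}{8j}}, \qquad a=\frac{2J}{M}=\frac{1}{\sqrt{2Mj}} \qand D=M|H|\rho.
\]

\begin{proposition}
\label{walk}
For every $0<\eps<1$ there are $r\geq 1$, an even $d\geq\max(6,1/\eps)$ and $0<\delta\leq 1/100$ with the following property. If a circuit has this value of $d$ and satisfies $R\kappa\leq\delta M$ and $r\leq\rho/J\leq 1000r$, then for all $n$ and $z$,
\begin{align}
\bP\big(M\,m_z(n)>(1+\eps)an\big)&\leq A\exp\big(-n/AM^2\big), \label{tail}\\
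M\,\bE\|w_z(X_n)\|&\geq(1-\eps)\min(an,D)-AM. \label{mean}
\end{align}
The constant $A$ depends only on $\eps$ and on an upper bound for $M/j$.
\end{proposition}

We begin with some preparations. For the part of the trajectory between two stopping times $\theta\leq\theta'$, we have
\begin{equation}
\label{Nbeta}
\bE N_\beta\leq 4\,\bE(\theta'-\theta)/\beta^2.
\end{equation}
To see this, place a mark whenever the walk has moved a distance $\lceil\beta/2\rceil$ since the previous mark. Each interval counted by $N_\beta$ contains a new mark, and the sum of the squared displacements between marks has expectation at most $\bE(\theta'-\theta)$.

Let $\theta_0$ be the first time that the particle is at $0\in\bZ/M$. \emph{Round} $\nu$ starts at time $\theta_\nu$ and ends at the first time $\theta_{\nu+1}$ that the particle is at $0$ after visiting a control site. Its \emph{outward part} ends at the first such visit. The rounds are independent and identically distributed. In this section, $o(1)$ refers to the limit $\delta\to0$ with $d$ fixed, and is uniform in the other parameters. Since $j\leq\delta M$, we have $J\to\infty$ in this limit.

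By the gambler's ruin formulas, the mean duration of a round is
\[
\tau=(1+o(1))M^2/2,
\]
and $\theta_0/M^2$ and $(\theta_{\nu+1}-\theta_\nu)/M^2$ have uniformly exponential tails. Let $K_\nu$ be the number of passages from one sign site to the other in the outward part of round $\nu$. From either sign site, a control site is reached before the other sign site with probability $(1+o(1))4j/M$. So $K_\nu/2J^2$ converges to a standard exponential variable, with uniformly exponential tails.

Let $p_\nu\in Q$ be the product of all switches made at control sites before round $\nu$. During the outward part, the state is $\pm p_\nu$, and its sign is refreshed at each visit to a sign site. The passages therefore contribute $Z_\nu p_\nu v$, where $Z_\nu$ is a sum of $K_\nu$ independent uniform signs. The variable $|Z_\nu|$ depends only on the outward part of round $\nu$. By the central limit theorem and uniform integrability,
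\begin{equation}
\label{moments}
\bE|Z_\nu|=(1+o(1))\sqrt{2/\pi}\;\bE\sqrt{K_\nu}=(1+o(1))J \qand \bE Z_\nu^2=\bE K_\nu\leq 3J^2.
\end{equation}
Apart from this, a round contributes at most two atoms, one before it first meets a sign site and one in its last step. At most one atom is added up to time $\theta_0$.

The sharp corner in \eqref{mean} comes from the following lemma.

\begin{lemma}
\label{corner}
For every $0<\eps<1$, one can choose $r$ and an even $d\geq\max(6,1/\eps)$ such that, for all small enough $\delta$, every circuit as in Proposition \ref{walk} satisfies
\[
\bE\,\Big\|w+\sum_{\nu=1}^m Z_\nu p_\nu v\Big\|\geq(1-\eps/4)Jm, \quad \textrm{for all $w\in V$ and $m\leq\frac{\rho|H|}{\bE|Z_0|}$}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{corner}]
List the control sites visited in a round, omitting immediate repetitions, and call each consecutive block $u_0,u_1,\ldots,u_R$ in the list a \emph{sweep}. Let $\phi_\nu$ be the number of sweeps in round $\nu$. The list is a nearest-neighbour walk on $\{0,\ldots,R\}$, which is stopped with probability $O(\delta)$ at each step. Hence $\phi_\nu\to\infty$ in probability as $\delta\to0$, uniformly given the outward part.

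In a unitary representation of $\Gamma$, averaging over a switch at $u_l$ gives the orthogonal projection $\Pi_l$ onto the $\sigma_l$-invariant vectors, and a sweep gives $\Pi_0\cdots\Pi_R$. A unit vector whose norm is nearly preserved by this product is nearly fixed by every $\sigma_l$. Since $\SL_3(\bZ)$ has Kazhdan's property (T) (see \cite{BHV}), there is $\gamma=\gamma(d)<1$, independent of $p$, which bounds the norm of the product on the functions of mean zero in $\ell^2(H)$. After increasing $\gamma$, we may assume that it also bounds the norm, on the functions of mean zero in $\ell^2(P)$, of the final part of the product, which corresponds to the generators of $\{1\}\times P$.

Let $y_\nu$ be the $H$-component of $p_\nu$. For $y\in H$, define
\[
\Sigma_y=\sum_{\nu:\,y_\nu=y}|Z_\nu|, \qquad \zeta_y=\max_{\nu:\,y_\nu=y}|Z_\nu| \qand \chi_y=\min\big(\Sigma_y,(\rho-\zeta_y)_+\big),
\]
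where $1\leq\nu\leq m$ and an empty maximum is zero. We first show that $\sum_y\chi_y$ is close to $\sum_y\Sigma_y$ on average. Given the trajectory and the switches at the sign sites, the probability that $y_\nu=y_{\nu'}$, for $\nu<\nu'$, is at most
\[
|H|^{-1}+\gamma^{\phi_\nu+\cdots+\phi_{\nu'-1}}.
\]
For small $\delta$, the expectation of $\gamma^{\phi_\nu}$ given the outward part is at most $1/2$. With $\bar\Sigma=m\,\bE|Z_0|/|H|\leq\rho$, we obtain
\[
\bE\sum_y(\Sigma_y-\bar\Sigma)^2\leq 3m\,\bE Z_0^2\leq 9mJ^2 \qand \bE\sum_y\zeta_y^2\leq 3mJ^2.
\]
The difference $\Sigma_y-\chi_y$ is at most $|\Sigma_y-\bar\Sigma|+\zeta_y$, and it vanishes unless $\Sigma_y>\rho/2$. The expected number of such $y$ is at most $3m/r$. By the Cauchy-Schwarz inequality,
\begin{equation}
\label{overflow}
\bE\sum_y\chi_y\geq m\,\bE|Z_0|-9mJ/\sqrt r.
\end{equation}

Next, for every $y$ and every coordinate $\iota$, there is a pattern of signs $\eta_\nu$ with
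\begin{equation}
\label{pattern}
\dist\Big(w(y)_\iota+\sum_{\nu:\,y_\nu=y}\eta_\nu Z_\nu,\;2\rho\bZ\Big)\geq\chi_y.
\end{equation}
Indeed, as the signs are changed one by one, the sum runs through an interval of length $2\Sigma_y$ in steps of size at most $2\zeta_y$. If this interval contains an odd multiple of $\rho$, then one of the values is within $\zeta_y$ of it. If not, one of its endpoints is at distance at least $\Sigma_y$ from $2\rho\bZ$.

It remains to see that some coordinate is likely to receive its pattern. Condition on the trajectory and on all switches, except for those at the control sites which carry the generators of $\{1\}\times P$. This determines every $Z_\nu$ and $y_\nu$. The $P$-components of the increments $p_{\nu-1}^{-1}p_\nu$ are conditionally independent, and the $\nu$-th one is within $|P|\gamma^{\phi_{\nu-1}}$ of the uniform distribution in total variation. Fix $y$, and replace the increments with $y_\nu=y$ by uniform ones. The corresponding atoms $p_\nu v$ then have independent uniform even sign vectors as their values at $y$, and the first $d-1$ coordinates of such a vector are independent uniform signs. If $y$ occurs at most $K$ times among the $y_\nu$, then some coordinate receives its pattern from \eqref{pattern}, except with probability at most $(1-2^{-K})^{d-1}$. At most $m/K$ points $y$ occur more often, and $\chi_y\leq\rho$. Thus the expectation in the lemma is at least
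\[
\bE\sum_y\chi_y-\frac{\rho m}{K}-(1-2^{-K})^{d-1}m\,\bE|Z_0|-\rho m|P|\,\bE\gamma^{\phi_0}.
\]
Recall that $\rho\leq 1000rJ$. In view of \eqref{moments} and \eqref{overflow}, it suffices to choose $r$, $K$ and $d$ large, in this order, and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{walk}]
Take $r$ and $d$ from Lemma \ref{corner}, and let $\delta$ be small. We allow $A$ to increase from line to line.

For \eqref{tail}, we may assume that $n/M^2$ is large. Let $m=\lceil(1+\eps/4)n/\tau\rceil$. By the exponential Chebyshev inequality, outside an event of probability $Ae^{-m/A}$ we have
\[
\theta_m>n, \qquad \sum_{\nu<m}(|Z_\nu|+2)\leq(1+\eps/4)Jm \qand \max_{\nu<m}K_\nu+3\leq\eps Jm/10.
\]
The second inequality bounds the mass of the rounds completed by time $n$, and the third bounds that of the unfinished round together with the initial segment. So $Mm_z(n)\leq(1+\eps)an$ outside this event.

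For \eqref{mean}, put $n_*=\lfloor\tau\rho|H|/\bE|Z_0|\rfloor$, so that $a(n_*+1)\geq(1-o(1))D$. Suppose first that $n\leq n_*$, and let $m=\lfloor n/\tau\rfloor$. Then
\[
\bE|\theta_{m+1}-n|=O\big(M^2(\sqrt m+1)\big).
\]
By \eqref{Nbeta} and Lemma \ref{types}(ii), the piece of the word between the times $n$ and $\theta_{m+1}$ has expected mass at most $A(\sqrt m+1)$. Lemma \ref{corner} now gives, for every $w\in V$,
\[
\bE\|w+w_z(X_n)\|\geq(1-\eps/4)Jm-2m-A(\sqrt m+1)\geq(1-\eps/2)\frac{an}{M}-A.
\]
If $n>n_*$, we condition on the first $n-n_*$ steps and apply this inequality to the last $n_*$ steps. This is possible because $w$ and $z$ are arbitrary and $\|\cdot\|$ is $Q$-invariant.
\end{proof}

\section{Prescribing the speed}

In this section we prove Theorem \ref{main}. Let $f$ be as in its statement, and put
\[
\omega(x)=\inf_{y\geq x}\frac{f(y)}{\sqrt{y\log y}}, \quad \textrm{for $x\geq 2$}.
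\]
Since $\omega$ increases to infinity, there is a non-decreasing unbounded positive function $\Psi$ with $\Psi(2x)\leq\frac65\Psi(x)$ for all $x$, and with $\Psi(x)\leq\omega(x)^{1/10}$ for large $x$.

\subsection{Choice of the circuits}
Each circuit will have a \emph{level} $k\geq 2$. For level $k$, take $r_k,d_k,\delta_k$ from Proposition \ref{walk} with $\eps=1/k$. Let $R_k$ be the corresponding value of $R$, and choose a power $B_k$ of $2$ with $4kR_k\leq\delta_kB_k$. Then choose a perfect square $J_k\geq 8B_kJ_{k-1}$, where $J_1=1$, which is large in terms of $k,r_k,d_k$ and $B_k$; the requirements appear in (a) and (b) below. Finally, let $A_k\geq k$ be large in terms of all these numbers. None of these choices depends on $f$.

We define points $x_1<x_2<\cdots$ and levels $2=k_1\leq k_2\leq\cdots$, and write
\[
\Delta_i=f(x_i) \qand \alpha_i=f(x_i)/x_i.
\]
Given $x_i$ and $k_i$, let $x_{i+1}$ be the least number such that
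\begin{equation}
\label{spacing}
\Delta_{i+1}\geq(1+1/k_i)\Delta_i \qand \alpha_i\geq(1+1/k_i)\alpha_{i+1}.
\end{equation}
By continuity, one of these is an equality. Both $x/f(x)$ and $f(x)^2/x$ tend to infinity. If we take $x_1$ large, and raise the level by one at sufficiently sparse indices, we can therefore arrange that $k_i\to\infty$ and
\begin{equation}
\label{slow}
A_{k_i}\leq\min\big(\Psi(1/\alpha_i),\,1/\alpha_i,\,\Delta_i\alpha_i\big), \quad \textrm{for all $i$}.
\end{equation}

We now define circuit $i$, writing $k=k_i$. Let $d=d_k$, let $M$ be the power of $4$ with $J_k\leq\alpha_iM/2<4J_k$, and put
\[
b=M/B_k \qand j=\big\lceil 1/(2M\alpha_i^2)\big\rceil.
\]
Let $p$ be the largest prime with $|H|\leq\Delta_i/(2r_kJM)$; it exists by \eqref{slow}. Let $\rho$ be the largest even integer not exceeding $\Delta_i/(M|H|)$. By Bertrand's postulate, the orders of $\SL_3(\bF_p)$ for consecutive primes have ratio less than $400$. Since $j$ is large by \eqref{slow}, we obtain
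\begin{equation}
\label{fit}
J_k/2\leq J\leq 4J_k, \qquad r_k\leq\rho/J\leq 1000r_k, \qquad 1-\frac1k\leq\frac{a_i}{\alpha_i},\ \frac{D_i}{\Delta_i}\leq 1.
\end{equation}
In particular, $2\leq j\leq b$ and $M/j\leq 128J_k^2$.

The sequence $M_i$ is non-decreasing. When the level changes, the condition $J_k\geq 8B_kJ_{k-1}$ gives $b_{i+1}\geq 2M_i$. By \eqref{spacing}, at most $2k$ circuits of level $k$ share a value of $M$, and we give them distinct values $\kappa\in\{b,3b,\ldots,(4k-1)b\}$. The resulting sequence is admissible, and Proposition \ref{walk} applies to circuit $i$ with $\eps=1/k_i$. Let $G$ be the associated group.

From now on, $o(1)$ refers to the limit $n\to\infty$, and $i_*$ is the index with $x_{i_*}\leq n<x_{i_*+1}$. By quasi-concavity,
\begin{equation}
\label{below}
\Delta_i\leq f(n) \quad \textrm{for $i\leq i_*$}, \qand \alpha_in\leq f(n) \quad \textrm{for $i>i_*$}.
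\end{equation}

\subsection{The lower bound}
If the first inequality in \eqref{spacing} is an equality at $i_*$, let $i=i_*$; otherwise let $i=i_*+1$. In both cases,
\[
\min(\alpha_in,\Delta_i)\geq(1-o(1))f(n).
\]
In particular, $1/\alpha_i\leq\sqrt n$ for large $n$, so the error term in \eqref{mean} is at most
\[
A_{k_i}/\alpha_i\leq\Psi(n)\sqrt n=o(f(n)).
\]
From \eqref{lower}, \eqref{mean} and \eqref{fit}, we get
\begin{equation}
\label{half}
\bE|X_n|\geq(1-o(1))f(n).
\end{equation}

\subsection{The upper bound}
Let $\cR$ be the diameter of the trajectory of $X_n$, and let $N_\beta$ refer to this trajectory. There is a word $g_0$ with the same image as $X_n$ in $E\wr\bZ$, whose trajectory stays in the same interval and consists of at most three monotone pieces. Then $\bE|g_0|\leq 3\,\bE\cR=O(\sqrt n)$, and $g=X_ng_0^{-1}$ is trivial in $E\wr\bZ$. We have $\cR<(N_\beta+1)\beta$ for every positive integer $\beta$. So, by Lemma \ref{types}, the element $g$ is trivial in a circuit unless $N_j\geq 1$, and it has type $(m,T)$ with
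\begin{equation}
\label{typeg}
m=\max_z m_z(n)+3(\cR/M+1)\leq 4N_j+8 \qand T=4N_b+5.
\end{equation}

We apply Proposition \ref{length} to $g$, with $I=\{i:N_{j_i}\geq 1\}$ and $W_i=\sqrt{J_{k_i}}$. The constant $C_i$ depends only on $d_{k_i}$ and $B_{k_i}$. Let $O_i$ denote the $i$-th term of the sum in that proposition, and set $m_i=O_i=0$ for $i\notin I$. Put
\[
s_n=\sqrt{\frac{n}{\omega(n)\log n}}.
\]
There are three kinds of circuits.

\medskip

(a) \emph{Saturated circuits: $i\leq i_*$.} Here we use the type from Lemma \ref{types}(i). Since $M|H|\rho\leq\Delta_i$ and $\rho\geq J_k/2$, we have, if $J_k$ is large enough,
\[
M_im_i\leq(1+4/k_i)\Delta_i \qand O_i\leq\Delta_i/k_i^2.
\]
By \eqref{spacing}, $\Delta_i/k_i^2\leq(2/k_i)(\Delta_i-\Delta_{i-1})$ for $i\geq 2$. Since $k_i\to\infty$ and $f(n)\to\infty$, it follows from \eqref{below} that
\[
\max_{i\leq i_*}M_im_i\leq(1+o(1))f(n) \qand \sum_{i\leq i_*}O_i=o(f(n)).
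\]

\medskip

(b) \emph{Ballistic circuits: $i>i_*$ and $1/\alpha_i\leq s_n$.} Here we use \eqref{typeg}. By \eqref{slow}, these circuits satisfy $M_i\leq\Psi(n)s_n\leq\sqrt n$ for large $n$, and there are $O(\Psi(n)\log n)$ of them. For each of them, the right-hand side of \eqref{tail} is at most
\[
\Psi(n)\exp\big(-\omega(n)\log n/\Psi(n)\big)=O(n^{-5}).
\]
Hence there is an event $\Omega_n$ of probability $1-O(n^{-2})$ on which $\cR\leq 10\sqrt{n\log n}$, and on which $M_im_z(n)\leq(1+1/k_i)\alpha_in$ for all these circuits and all $z$. As $\alpha_in\geq\sqrt{\omega(n)\,n\log n}$, we find that, on $\Omega_n$ and uniformly in $i$,
\[
M_im_i\leq(1+o(1))\alpha_in\leq(1+o(1))f(n).
\]
By \eqref{Nbeta} and $b_i\leq\sqrt n$, we also have
\[
M_i\,\bE(T_i+1)\leq 22B_{k_i}^2\,n/M_i\leq 11B_{k_i}^2\,\alpha_in/J_{k_i}.
\]
So $\bE[O_i1_{\Omega_n}]\leq\alpha_in/k_i^2$, if $J_k$ is large enough. By \eqref{spacing}, $\alpha_i/k_i^2\leq(2/k_i)(\alpha_i-\alpha_{i+1})$, and the sum of these expectations is at most $2f(n)/k_{i_*}=o(f(n))$.

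\medskip

(c) \emph{Distant circuits: $i>i_*$ and $1/\alpha_i>s_n$.} If $i\in I$, then \eqref{typeg} shows that $m_i$ and $T_i+1$ are at most $12N_{j_i}$. By \eqref{Nbeta},
\[
\bE(M_im_i+O_i)\leq A_{k_i}\alpha_in\leq\Psi(1/\alpha_i)\,\alpha_in.
\]
By \eqref{spacing} and \eqref{slow}, at most $\Psi(2x)$ indices satisfy $x<1/\alpha_i\leq 2x$. Thus the sum of these expectations is at most
\[
n\sum_{l\geq 0}\frac{\Psi(2^{l+1}s_n)^2}{2^ls_n}=O\Big(\Psi(n)^2\sqrt{\omega(n)\,n\log n}\Big)=o(f(n)).
\]

\medskip

Outside $\Omega_n$ we use the bound $|X_n|\leq n$. Altogether, Proposition \ref{length} yields
\[
\bE\big(|X_n|-f(n)\big)_+=o(f(n)).
\]
By \eqref{half}, the negative part of $|X_n|-f(n)$ then also has expectation $o(f(n))$, which proves Theorem \ref{main}. \qed

\end{document}
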